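# The cross-polytope has maximal volume among polytopes with 2d vertices in the ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension $d$, the regular cross-polytope is the unique polytope of maximal volume with at most $2d$ vertices in the unit ball. More generally, we determine the largest polytopes with $d+k$ vertices in the ball whenever $k$ divides $d$, and whenever $d\ge 2\cdot10^5k^2$. They consist of $k$ mutually orthogonal regular simplices. In the same cases we prove Filliman's conjecture on the largest projections of the regular simplex. We also answer a question of Horváth and Lángi on polytopes with $d+3$ vertices.

## 1. Introduction

Which $N$ points in the unit ball of $\mathbb R^d$ have the convex hull of largest volume? The problem goes back to L. Fejes Tóth [FT]; see also [BMP]. For $N=d+1$ the answer is the regular simplex. For $N=2d$ the natural candidate is the regular cross-polytope. Its optimality is classical for $d\le3$, but to my knowledge it has remained open in general dimension.

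Throughout, $d\ge2$, $k\ge1$, $N=d+k$, and
$$D(x)=d!\,\operatorname{vol}_d\operatorname{conv}\{x_1,\dots,x_N\}.$$
An *orthogonal sum of type* $(n_1,\dots,n_k)$, where $\sum n_j=N$, consists of the vertices of $k$ regular simplices, with $n_1,\dots,n_k$ vertices, that are centred at the origin and lie in mutually orthogonal subspaces. A type or a partition is *balanced* if its sizes differ by at most one.

### Previous results

* For $d=3$, Berman and Hanes [BH] treated $N\le 8$, and the case $N=12$ is in [FT]. Hoehner and Ledford [HLe] and Hoehner [Ho] recently treated $N=9,10,32$.
* In general dimension, Horváth and Lángi [HL] obtained the balanced orthogonal sum as the maximizer for $N=d+2$, and for $N=d+3$ with $d$ odd. For even $d$ they asked whether a maximizer with $d+3$ vertices must be non-cyclic [HL, Problem 2]. For $N=2d$ they showed that the regular cross-polytope is optimal within its own combinatorial type.
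* For arbitrary $N$, the maximal volume is known up to a factor $C^d$ [BF, CP, Gl].
* Filliman [Fi] determined the largest $d$-dimensional projections of the regular simplex $T_N=\operatorname{conv}\{e_1,\dots,e_N\}$ for certain $d$ and $N$. He conjectured (see [NT, Conjecture 7]) that the maximum is always attained at
$$E_{\mathcal C}=\Big\{t\in\mathbb R^N:\ \sum_{i\in C_j}t_i=0\text{ for } j=1,\dots,k\Big\},$$
where $\mathcal C=(C_1,\dots,C_k)$ is a balanced partition of $\{1,\dots,N\}$.
* Ivanov [I1] recently solved the corresponding problem for projections of the cross-polytope. His inequality is sharp for centrally symmetric polytopes. For $2d$ arbitrary unit vectors it gives $D\le 2^{3d/2}$, whereas the cross-polytope has $D=2^d$. The analogue of our question for the inradius is the subject of [I2].

### New results

**Theorem 1.** *The convex hull of $2d$ points in the unit ball of $\mathbb R^d$ has volume at most $2^d/d!$. Equality holds exactly for the vertices of an inscribed regular cross-polytope.*

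This follows from the case $k=d$ of the next inequality.

**Theorem 2.** *For all $x_1,\dots,x_N\in\mathbb R^d$, not all zero,*
$$D(x)\le\Big(\frac Nk\Big)^{k/2}\Big(\frac1d\sum_{i=1}^N|x_i|^2\Big)^{d/2}.$$
*Equality holds if and only if $k$ divides $d$ and the points have equal norms and form an orthogonal sum of type $(N/k,\dots,N/k)$. In particular, points in the unit ball satisfy*
$$D(x)\le U(d,k):=\sqrt{\frac{N^N}{d^d\,k^k}}.$$

**Theorem 3.** *Suppose that $k$ divides $d$, or that $d\ge2\cdot10^5k^2$.*

*(a) The configurations of $N$ points in the unit ball that maximize $D$ are exactly the balanced orthogonal sums of unit vectors. Their volume is*
$$\frac1{d!}\prod_{j=1}^k\frac{n_j^{n_j/2}}{(n_j-1)^{(n_j-1)/2}}.$$

*(b) The $d$-dimensional subspaces onto which $T_N$ has the largest orthogonal projection are exactly the subspaces $E_{\mathcal C}$ with $\mathcal C$ balanced. The maximal volume is $\sqrt{n_1\cdots n_k}/d!$, where $n_j=|C_j|$.*

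**Proposition 4.** *For every even $d\ge4$, a polytope of maximal volume with $d+3$ vertices in the unit ball is not cyclic.*

### Method

The strategy comes from the work of Dragnev and Musin [DM] on the logarithmic energy of $d+2$ points. They show that stationarity produces an $N\times N$ matrix whose rank is controlled by $N-d$. They factor this matrix and use convexity to show that the factors coincide in groups. The groups are the orthogonal simplices.

In [DM] the factors are numbers. For the volume they are vectors in $\mathbb R^k$, which form the Gale dual (Naimark complement) of a tight frame. Our convexity step is Lemma 6. Its starting point, that the probabilities of the cones over the facets add up to at most one, is taken from Ivanov [I1]. In place of his Gaussian measure we use a measure built from the stationary configuration, and we evaluate it in the dual space.

Sections 2–4 prove Theorems 1 and 2. Section 5 proves Theorem 3, and Section 6 proves Proposition 4.

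## 2. Stationarity and the dual configuration

We treat two problems together:

* **(A)** maximize $D(x)$ subject to $|x_i|\le1$ for all $i$;
* **(B)** maximize $D(x)$ subject to $\sum_i|x_i|^2\le d$.

Both feasible sets are compact and convex. The projections of $e_1,\dots,e_N$ onto any $d$-dimensional subspace are feasible for (B). With $0\log0=0$, put
$$\psi(q)=\begin{cases}-q\log q-(1-q)\log(1-q)&\text{in (A)},\\ -q\log q&\text{in (B)}.\end{cases}$$

A *block configuration* is an orthogonal sum whose simplices have circumradius $1$ in (A), and edge length $\sqrt2$ in (B). In (B) we allow a block to consist of a single zero vector. Thus the block configurations of (B) are, up to isometry, the projections of $e_1,\dots,e_N$ onto the spaces $E_{\mathcal C}$.

A regular simplex with $n$ vertices and edge length $\sqrt2$ has $(n-1)!\operatorname{vol}=\sqrt n$ and circumradius $\sqrt{1-1/n}$. The quantity $(\dim)!\operatorname{vol}$ is multiplicative over the blocks. Hence a block configuration satisfies
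$$2\log D=\sum_{j=1}^k f(n_j),\qquad f(n):=n\,\psi(1/n).\tag{1}$$
Here $f(n)=n\log n-(n-1)\log(n-1)$ in (A), and $f(n)=\log n$ in (B). Both functions are strictly concave.

**In the rest of this section and in Section 3, $x$ is a maximizer of (A) or (B).** Let $P=\operatorname{conv}\{x_i\}$ and $V=\operatorname{vol}P>0$. Triangulate $P$ using its vertices, choosing one index $i$ for each vertex. Let $\mathcal F$ be the family of index sets of the $(d-1)$-simplices lying in $\partial P$. For $F\in\mathcal F$, let $A_F$ be the $(d-1)$-volume of that simplex, $\nu_F$ its outer unit normal, and $x_F$ the matrix with columns $x_i$, $i\in F$.

We show below that the origin is interior to $P$. Granting this, let $h_F>0$ be the distance from the origin to the hyperplane of $F$, and define
$$y_F=\frac{\nu_F}{h_F},\qquad \pi(F)=\frac{h_FA_F}{dV}=\frac{|\det x_F|}{D(x)}.$$
Then $\pi$ is a probability measure on $\mathcal F$. Also $\langle x_i,y_F\rangle\le1$ for all $i$, with equality if $i\in F$. Write
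$$S=\{1,\dots,N\}\setminus F,\qquad s_i=\mathbf 1_{\{i\in S\}},\qquad q_i=\mathbb E_\pi s_i,\qquad p_i=1-q_i .$$
Thus $\sum s_i=\sum q_i=k$.

**Lemma 5.** *The origin is interior to $P$. Put $w_i=p_i$ in (A) and $w_i=1$ in (B). Then $w_i>0$, $q_i>0$ and $p_i=w_i|x_i|^2$ for all $i$. Moreover,*
$$\sum_iw_ix_i=0,\qquad\sum_iw_ix_ix_i^T=I_d,\tag{2}$$
$$\mathbb E_\pi y_F=0,\qquad \mathbb E_\pi[s_iy_F]=-w_ix_i.\tag{3}$$

*Proof.* This is a first-variation argument; compare [BH, HL]. Put
$$g_i=\frac1{dV}\sum_{F\ni i}A_F\nu_F .$$
If $\Psi:P\to\mathbb R^d$ is continuous and affine on each simplex of the triangulation, the divergence theorem gives
$$\frac1V\int_P\operatorname{div}\Psi=\sum_i\langle g_i,\Psi(x_i)\rangle .$$
Taking $\Psi$ constant, and then linear, we obtain
$$\sum_i g_i=0,\qquad \sum_i g_ix_i^T=I_d.\tag{4}$$

Now let $x'$ be feasible, and prescribe $\Psi(x_i)=x_i'-x_i$ at the vertices of the triangulation. The map $\Psi$ is Lipschitz. So for small $t>0$ the map $\mathrm{id}+t\Psi$ is injective, and it sends $P$ into the convex hull of the feasible configuration $x+t(x'-x)$. Its image has volume $V+t\int_P\operatorname{div}\Psi+O(t^2)$. By maximality,
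$$\sum_i\langle g_i,x_i'-x_i\rangle\le0\quad\text{for every feasible }x'.$$

In (A), it follows that $g_i=w_ix_i$ for some $w_i\ge0$, and that $|x_i|=1$ whenever $g_i\neq0$. In (B), it follows that $g_i=wx_i$ for a common $w>0$, and that $\sum|x_i|^2=d$. Taking the trace in (4) then gives $w=1$. In both cases (4) becomes (2).

Suppose that $\langle z,x_i\rangle\le0$ for all $i$. The first identity in (2) gives $w_i\langle z,x_i\rangle=0$ for all $i$, and the second then gives $z=0$. So the origin is interior to $P$.

We can now write $g_i=\mathbb E_\pi[(1-s_i)y_F]$. Summing over $i$ gives $\mathbb E_\pi y_F=0$, and (3) follows. Taking the inner product with $x_i$ gives $p_i=\langle g_i,x_i\rangle=w_i|x_i|^2$.

In (A), no $x_i$ lies in the convex hull of the other points, since moving it to a point of the ball outside $P$ would increase the volume. Hence $p_i>0$, so $g_i\ne0$, $|x_i|=1$ and $w_i=p_i$.

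Finally, if $q_i=0$, then (3) gives $w_ix_i=0$. Then $p_i=0$, which contradicts $p_i+q_i=1$. ∎

Put $v_i=\sqrt{w_i}\,x_i$. By (2), the $d\times N$ matrix with columns $v_i$ has orthonormal rows. Complete it to an orthogonal $N\times N$ matrix with columns $(v_i,u_i)$, where $u_i\in\mathbb R^k$. Then
$$\langle u_i,u_j\rangle=\delta_{ij}-\langle v_i,v_j\rangle,\qquad \sum_iu_iu_i^T=I_k,\qquad\sum_iv_iu_i^T=0.\tag{5}$$
Complementary minors of an orthogonal matrix agree up to sign, so
$$|\det v_F|=|\det u_S|.\tag{6}$$
Since $|u_i|^2=1-p_i=q_i>0$, we may write $u_i=\sqrt{q_i}\,\theta_i$ with $|\theta_i|=1$. Then
$$\sum_iq_i\theta_i\theta_i^T=I_k.\tag{7}$$

The proof rests on the two roles of $q_i$. It is the weight in (7), and it is also the probability that $i\notin F$.

## 3. The basic inequality

Let $\varphi$ and $\Phi$ be the standard normal density and distribution function. Put $L=\log(\varphi/\Phi)$, a smooth function of at most quadratic growth. Let $\gamma$ be the standard Gaussian measure on $\mathbb R^k$. For $F\in\mathcal F$ define
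$$Z_F(z)=\sum_{i=1}^N(s_i-q_i)\,L(\langle\theta_i,z\rangle),\qquad J_F=\int_{\mathbb R^k} e^{Z_F}\,d\gamma .$$
Each $\langle\theta_i,z\rangle$ is standard normal under $\gamma$, and $\sum(s_i-q_i)=0$. Therefore $\int Z_F\,d\gamma=0$. By Jensen's inequality,
$$J_F\ge1,\quad\text{with equality only if }Z_F\equiv0.\tag{8}$$

**Lemma 6.** *We have*
$$\sum_{F\in\mathcal F}|\det v_F|\;J_F\prod_{j\in S}\sqrt{q_j}\ \le\ 1 .$$

*Proof.* Let $\xi_1,\dots,\xi_N$ be independent random variables with
$$\mathbb P(\xi_i\le t)=\Phi(t)^{q_i},$$
and put $Y=-\sum_i\sqrt{q_i}\,\xi_iv_i$.

Fix $F\in\mathcal F$. By (6), the vectors $\theta_j$, $j\in S$, form a basis of $\mathbb R^k$. Let $z$ be the unique solution of $\langle\theta_j,z\rangle=\xi_j$, $j\in S$. Let $\Omega_F$ be the event that $\xi_i<\langle\theta_i,z\rangle$ for all $i\in F$.

By (5), $\sum_i\sqrt{q_i}\langle\theta_i,z\rangle v_i=0$. Hence
$$Y=\sum_{i\in F}\sqrt{q_i}\,\big(\langle\theta_i,z\rangle-\xi_i\big)\,v_i .$$
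On $\Omega_F$, the vector $Y$ therefore lies in the interior of the cone spanned by the $x_i$, $i\in F$. These open cones are pairwise disjoint, so $\sum_F\mathbb P(\Omega_F)\le1$.

To compute $\mathbb P(\Omega_F)$, condition on $(\xi_j)_{j\in S}$ and change variables to $z$. With $z_i=\langle\theta_i,z\rangle$, we get
$$\mathbb P(\Omega_F)=|\det\theta_S|\int_{\mathbb R^k}\prod_{j\in S}q_j\Phi(z_j)^{q_j-1}\varphi(z_j)\prod_{i\in F}\Phi(z_i)^{q_i}\,dz .$$
Since $\Phi=\varphi e^{-L}$, the integrand equals
$$\Big(\prod_{j\in S}q_j\Big)\,e^{Z_F(z)}\prod_{i=1}^N\varphi(z_i)^{q_i}.$$
By (7), the last product is $(2\pi)^{-k/2}e^{-|z|^2/2}$. Using (6), we conclude that
$$\mathbb P(\Omega_F)=|\det\theta_S|\,J_F\prod_{j\in S}q_j=|\det v_F|\,J_F\prod_{j\in S}\sqrt{q_j}.\qquad∎$$

Define the *defect* $\delta=\mathbb E_\pi\log J_F$. By (8), $\delta\ge0$.

**Corollary 7.** *We have* $\;2\log D(x)+2\delta\le\sum_i\psi(q_i)$.

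*Proof.* Since $|\det v_F|=D(x)\,\pi(F)\prod_{i\in F}\sqrt{w_i}$, Lemma 6 says that
$$D(x)\;\mathbb E_\pi\Big[J_F\prod_{i\in F}\sqrt{w_i}\prod_{j\in S}\sqrt{q_j}\Big]\le1.$$
Take logarithms and apply Jensen's inequality:
$$2\log D(x)+2\delta\le-\sum_ip_i\log w_i-\sum_iq_i\log q_i .$$
In both problems the right side is $\sum\psi(q_i)$. ∎

**Lemma 8.** *If $\delta=0$, then $x$ is a block configuration, and $q_i=1/n$ whenever $i$ lies in a block of size $n$.*

*Proof.* Put $M_F=\sum_{j\in S}\theta_j\theta_j^T$. By (8), $Z_F\equiv0$ for every $F$. The Hessian of $Z_F$ at the origin is $L''(0)(M_F-I_k)$, and $L''(0)=2/\pi-1\ne0$. Thus $M_F=I_k$ for every $F\in\mathcal F$.

Fix $F$. The $k$ vectors $\theta_j$, $j\in S$, form an orthonormal basis. For each $i\in F$, the set $F\setminus\{i\}$ lies in a second member $F'=(F\setminus\{i\})\cup\{j\}$ of $\mathcal F$, with $j\in S$. From $M_{F'}=M_F$ we get $\theta_i=\pm\theta_j$. So the $k$ sets
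$$C_j=\{i:\theta_i=\pm\theta_j\},\qquad j\in S,$$
partition $\{1,\dots,N\}$. By (5), vectors $v_i$ from different sets are orthogonal.

For $i\in C_j$ write $u_i=c_i\theta_j$. By (5), $c=(c_i)_{i\in C_j}$ is a unit vector, and the Gram matrix of $(v_i)_{i\in C_j}$ is $I-cc^T$. The kernel of this matrix is spanned by $c$.

By orthogonality, the relation $\sum\sqrt{w_i}\,v_i=0$ from (2) holds within each $C_j$. Therefore $c$ is proportional to $(\sqrt{w_i})_{i\in C_j}$. So the $c_i$ have a common sign, and $q_i/w_i$ is constant on $C_j$. In both problems $q_i/w_i$ is a strictly increasing function of $q_i$. Hence $q_i=1/n$ on $C_j$, where $n=|C_j|$.

The Gram matrix is thus $I-\frac1n\mathbf 1\mathbf 1^T$. This is the Gram matrix of a centred regular simplex with edge length $\sqrt2$. Since $x_i=v_i/\sqrt{w_i}$, the lemma follows. ∎

## 4. Proofs of Theorems 1 and 2

By homogeneity, the inequality in Theorem 2 says that the maximum in (B) is at most $(N/k)^{k/2}$. For a maximizer, Corollary 7 and the concavity of $-q\log q$ give
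$$2\log D(x)\le-\sum_iq_i\log q_i-2\delta\le k\log\frac Nk .$$
This proves the inequality.

Suppose that a configuration with $\sum|x_i|^2=d$ attains equality. Then it is a maximizer with $\delta=0$, and by strict concavity $q_i=k/N$ for all $i$. By Lemma 8 it is a block configuration with all blocks of size $N/k$. In particular, $k$ divides $d$. Conversely, such a configuration attains equality by (1). This proves Theorem 2.

For $k=d$ and $|x_i|\le1$, Theorem 2 gives $D(x)\le2^{d/2}2^{d/2}=2^d$. Equality holds exactly for $d$ mutually orthogonal pairs of opposite unit vectors. This proves Theorem 1. ∎

## 5. Proof of Theorem 3

If $k$ divides $d$, both parts follow from Theorem 2. For uniqueness in (b), note that the Gram matrix of the projections of $e_1,\dots,e_N$ onto a subspace is the matrix of that projection. It therefore determines the subspace.

In general we must show that the numbers $1/q_i$ are forced to be integers. Let $x$ be a maximizer of (A) or (B), keep the notation of Sections 2 and 3, and put $\rho_{ij}=\langle\theta_i,\theta_j\rangle$. We first make (8) quantitative.

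**Lemma 9.** *For every $F\in\mathcal F$ and $j\in S$,*
$$r_j(F):=\sum_{i\in S\setminus\{j\}}\rho_{ij}^2\le720\log J_F .$$

*Proof.* We have $-L(t)=\log\int_0^\infty e^{ta-a^2/2}\,da$. So $-L''(t)$ is the variance of the density $\varphi(a-t)/\Phi(t)$ on $a>0$. A density bounded by $K$ has variance at least $1/(12K^2)$. Also $-L''=1+(\log\Phi)''\le1$, because $\Phi$ is log-concave. Hence
$$\frac\pi6\,\Phi(t)^2\le-L''(t)\le1.$$

Let $X$ be a standard normal variable and put $\ell(v)=\mathbb EL(\sqrt v\,X)$. Gaussian integration by parts gives $\ell'(v)=\frac12\mathbb EL''(\sqrt v\,X)$. Since $\mathbb E\,\Phi(X)^2=1/3$,
$$\ell'(1)\le-\frac\pi{36}<-\frac1{12}.$$
Differentiating the Gaussian density with respect to $v$, and using $\mathbb E(X^2-1)=0$, we get
$$\ell''(v)=\frac1{4v}\,\mathbb E\Big[(X^2-1)\Big(L''(\sqrt v\,X)+\frac12\Big)\Big].$$
Thus $|\ell''(v)|\le\sqrt2/(8v)<1/2$ for $v\ge1/2$.

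Let $\sigma$ be the operator norm of $M_F-I_k$. Choose a unit eigenvector $e$ of $M_F$ whose eigenvalue $\mu>0$ satisfies $|\mu-1|=\sigma$. Put
$$\tau=\frac{1-\mu}{6(\mu+3)},\qquad t_i=\langle\theta_i,e\rangle^2\in[0,1].$$
Then $|\tau|\le1/6$, $\sum s_it_i=\mu$ and $\sum q_it_i=1$.

Let $\gamma_\tau$ be the centred Gaussian measure with covariance $I_k+\tau ee^T$. Its relative entropy with respect to $\gamma$ is $\frac12(\tau-\log(1+\tau))\le\tau^2/2$. Jensen's inequality with respect to $\gamma_\tau$, followed by Taylor's formula for $\ell$, gives
$$\begin{aligned}\log J_F&\ge\int Z_F\,d\gamma_\tau-\frac{\tau^2}2=\sum_i(s_i-q_i)\,\ell(1+\tau t_i)-\frac{\tau^2}2\\
&\ge\ell'(1)\,\tau(\mu-1)-\frac{\tau^2}4(\mu+1)-\frac{\tau^2}2\\
&\ge\frac{\sigma^2}{144(\mu+3)}\ \ge\ \frac{\sigma^2}{144(\sigma+4)}\ \ge\ \frac{\min(\sigma,\sigma^2)}{720}.\end{aligned}$$

Finally, $r_j(F)=\langle\theta_j,(M_F-I_k)\theta_j\rangle\le\sigma$. The Gram matrix $\Gamma=(\rho_{il})_{i,l\in S}$ has the same spectrum as $M_F$, and $r_j(F)$ is the squared norm of a column of $\Gamma-I$. So $r_j(F)\le\sigma^2$ as well. ∎

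Now assume $d\ge2\cdot10^5k^2$, and let $m=\lfloor N/k\rfloor$. Then $N<(m+1)k$ and $d<mk$, so
$$m>2\cdot10^5k .$$
We prove that $\delta=0$ by comparing it with
$$\Delta=\sum_iq_i\Delta_i,\qquad\text{where}\quad \Delta_i=\sum_jq_j\rho_{ij}^2(1-\rho_{ij}).$$

**Step 1: comparison with the balanced configuration.** Let $\Lambda$ be the affine function that agrees with $\psi$ at the endpoints of $I_m=[\frac1{m+1},\frac1m]$, and put $\varepsilon=\psi-\Lambda$.

A balanced type has all $n_j\in\{m,m+1\}$. By (1), the balanced block configuration has
$$2\log D=\sum_jn_j\Lambda(1/n_j)=\sum_i\Lambda(q_i).$$
The last equality uses $\sum n_j=N$ and $\sum q_i=k$. Since $x$ is a maximizer, Corollary 7 yields
$$0\le2\delta\le\sum_i\varepsilon(q_i).\tag{9}$$

By concavity, $\varepsilon\le0$ outside $I_m$. For $q\in I_m$, let $\eta(q)$ be the distance from $q$ to the nearer endpoint. On $I_m$ we have $-\psi''(q)\le2/q\le2(m+1)$, and $I_m$ has length $1/(m(m+1))$. Hence
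$$\varepsilon(q)\le(m+1)\Big(q-\frac1{m+1}\Big)\Big(\frac1m-q\Big)\le\frac{\eta(q)}m\le\frac1{2m^2(m+1)}.\tag{10}$$
So the positive terms in (9) add up to at most $k/(2m^2)$, which is less than $2/(3m)$.

On the other hand, $\varepsilon(1/m)=0$, $\varepsilon'(1/m)\le0$ and $\varepsilon''(q)\le-1/q$. It follows that $\varepsilon(q)\le-2/(3m)$ for $q\ge3/m$. By (9),
$$q_i<3/m\quad\text{for all }i.\tag{11}$$

**Step 2: the defect controls $\Delta$.** Put $\beta_j=1-\langle x_j,y_F\rangle$. Then $\beta_j\ge0$, and $\beta_j=0$ for $j\in F$.

By (2), $\sum w_j\beta_j=\sum w_j$. This sum equals $d$ in (A) and $N$ in (B). By (11), $q_j/w_j$ is at most $6/m$ in (A) and at most $3/m$ in (B). In both cases,
$$\sum_jq_j\beta_j\le6k\quad\text{for every }F.\tag{12}$$

Let $a_i=\sqrt{q_i/w_i}$. For $i\ne j$, identities (3) and (5) give
$$\mathbb E_\pi[s_i\beta_j]=q_i+w_i\langle x_i,x_j\rangle=q_i\Big(1-\frac{a_j}{a_i}\rho_{ij}\Big).$$
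The left side is nonnegative. Using this for both $(i,j)$ and $(j,i)$, we obtain
$$\rho_{ij}\le\min(a_i/a_j,\ a_j/a_i).\tag{13}$$
We also obtain
$$\mathbb E_\pi[s_iq_j\beta_j+s_jq_i\beta_i]=q_iq_j\Big[\Big(1-\frac{a_j}{a_i}\rho_{ij}\Big)+\Big(1-\frac{a_i}{a_j}\rho_{ij}\Big)\Big]\ge q_iq_j(1-\rho_{ij}).$$
Indeed, if $\rho_{ij}\ge0$, then both terms in the bracket are nonnegative and one of them is at least $1-\rho_{ij}$. If $\rho_{ij}<0$, the bracket is at least $2$.

Multiply by $\rho_{ij}^2$ and sum over all ordered pairs $i\neq j$. By Lemma 9 and (12),
$$\Delta\le2\,\mathbb E_\pi\sum_{j\in S}q_j\beta_j\,r_j(F)\le8640\,k\,\delta.\tag{14}$$

**Step 3: $\Delta$ controls the failure of integrality.** Fix $i$ with $q_i\in I_m$. Let $n$ be the number of indices $j$, including $j=i$, with $\rho_{ij}>1/2$.

Consider such an index $j$ and write $\rho=\rho_{ij}$. We have $q_j=a_j^2/(1+a_j^2)$ in (A) and $q_j=a_j^2$ in (B). In both cases $q_i/q_j$ lies between $1$ and $a_i^2/a_j^2$. So (13) gives $\rho^2\le q_i/q_j\le\rho^{-2}$, which is also trivially true for $j=i$. Therefore
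$$0\le q_i-q_j\rho^2\le q_j\rho^2(1-\rho)\,\frac{1+\rho+\rho^2+\rho^3}{\rho^4}\le30\,q_j\rho^2(1-\rho).$$

For every other $j$ we have $q_j\rho_{ij}^2\le2q_j\rho_{ij}^2(1-\rho_{ij})$. By (7), $\sum_jq_j\rho_{ij}^2=1$. Summing over $j$ gives
$$|nq_i-1|\le30\Delta_i.$$
The integer $n$ satisfies either $n\le m$ or $n\ge m+1$. In either case $|nq_i-1|\ge m\,\eta(q_i)$. By (10) and $q_i\ge1/(m+1)$,
$$\varepsilon(q_i)\le\frac{30\Delta_i}{m^2}\le\frac{35}m\,q_i\Delta_i .$$
This bound also holds when $q_i\notin I_m$, since then $\varepsilon(q_i)\le0$.

**Conclusion.** Combining Step 3 with (9) and (14), we get
$$2\delta\le\frac{35}m\,\Delta\le\frac{302400\,k}m\,\delta .$$
Since $m>2\cdot10^5k$, this forces $\delta=0$.

By Lemma 8, every maximizer of (A) or (B) is a block configuration. By (1) and the strict concavity of $f$, its type is balanced. For (A), this is part (a). For (B), the maximizers are the projections of $e_1,\dots,e_N$ onto the balanced spaces $E_{\mathcal C}$. Every $d$-dimensional projection is feasible for (B), so part (b) follows. ∎

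## 6. The remaining cases, and the proof of Proposition 4

Let $k\le d$, so that $m=\lfloor N/k\rfloor\ge2$. Let $D_*$ be the value of $D$ at the balanced orthogonal sum of unit vectors. In (A) we have $f''(n)=-1/(n(n-1))$. So on $[m,m+1]$ the function $f$ exceeds its chord by at most $1/(8m(m-1))$. Since $2\log U(d,k)=kf(N/k)$, Theorem 2 gives
$$D_*\le\max_{|x_i|\le1}D(x)\le U(d,k)\le D_*\exp\Big(\frac k{16m(m-1)}\Big).\tag{15}$$
I expect the maximum to equal $D_*$ for all $k\le d$. This is not proved here outside the range of Theorem 3, and neither is Filliman's conjecture. The estimate (15) does suffice to exclude cyclic polytopes when $k=3$.

*Proof of Proposition 4.* Let $N=d+3=2b+1\ge7$, and let the $x_i$ be the vertices of a cyclic polytope in the unit ball. Translate them so that $\sum x_i=0$. This does not increase $\sum|x_i|^2$, so the matrix $Q=\sum x_ix_i^T$ satisfies $\det Q\le(N/d)^d$.

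Put $v_i=Q^{-1/2}x_i$. Since $\sum v_i=0$, we can choose complementary vectors as in (5) of the form $u_i=(N^{-1/2},\zeta_i)$. Here $\zeta_i\in\mathbb R^2=\mathbb C$ and $\sum|\zeta_i|^2=2$. By (6),
$$D(x)\le(N/d)^{d/2}\,W,\qquad W=\sum_S|\det u_S|,$$
where $S$ runs over the complements of the facets.

The $\zeta_i$ form a Gale transform of the polytope. So the sets $S$ are the triples whose triangle $\operatorname{conv}\{\zeta_i:i\in S\}$ contains the origin in its interior. For even $d$, the regular $N$-gon is a Gale diagram of this cyclic polytope [Gr, §6.3; HL, §3]. We may therefore index the vertices by $\mathbb Z/N$ so that the sets $S$ are the triples whose three cyclic gaps are all at most $b$.

Two triangles that share an edge and contain the origin in their interiors lie on the same side of that edge. This holds both for the $\zeta_i$ and for the regular $N$-gon. The facet adjacency graph is connected, so after a reflection we may assume that all our triangles are positively oriented in the cyclic order of their indices.

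For $1\le g\le b$, the pair $(i,i+g)$ is an edge of exactly $g$ of these triangles. Expanding each determinant along the constant row gives
$$W=N^{-1/2}\sum_{i\in\mathbb Z/N}\sum_{g=1}^bg\,\operatorname{Im}(\bar\zeta_i\zeta_{i+g}).$$
The discrete Fourier transform diagonalizes the double sum. Its eigenvalues are $0$ and
$$\sum_{g=1}^bg\sin\frac{2\pi ag}N=\frac{(-1)^{a+1}N}{4\sin(\pi a/N)},\qquad 1\le a\le N-1,$$
as one sees by differentiating the Dirichlet kernel. Hence $W\le\sqrt N/(2\sin(\pi/N))$.

For $N\ge7$ we have $N\sin(\pi/N)>3$. Using (15) in the last step,
$$D(x)\le\frac{3\sqrt3}{2N\sin(\pi/N)}\,U(d,3)<\frac{\sqrt3}2\,U(d,3)<e^{-3/32}\,U(d,3)\le D_* .$$
So the cyclic polytope is not a maximizer. ∎
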